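# Special functions at finite places: the $v$-adic period conjecture, multiple zeta values, and orders of vanishing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the algebraic relations among the values of solutions of Frobenius difference equations at any place of $\mathbb F_q(\theta)$. We deduce the $v$-adic period conjecture for $t$-motives and the algebraic independence of $v$-adic Drinfeld logarithms. We prove the Chang–Chen–Mishiba conjecture on $v$-adic multiple zeta values. We also prove that the order of vanishing of the $v$-adic $L$-series of an Anderson $t$-module is independent of $v$, as conjectured by Lucas after Caruso and Gazda. The version of that conjecture for arbitrary $t$-motives is false.

## 1. Introduction

Put $k=\mathbb F_q(\theta)$, $F=\mathbb F_q(t)$ and $\mathcal K=\bar k(t)$. The twist $f^{(n)}$ raises the coefficients of $f$ to the power $q^n$ and fixes $t$. The letter $v$ denotes a finite place of $k$, and also its monic generator.

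Gazda and Maurischat [GM] continue the special functions of an Anderson module to the point $t=\theta$, and recover the periods as residues there. Special functions solve Frobenius difference equations, and these equations make sense at every place. At finite places their solutions give crystalline periods, $v$-adic logarithms and $v$-adic zeta values. We determine the algebraic relations among these numbers.

### Previous results

At $\infty$, the criterion of Anderson–Brownawell–Papanikolas [ABP] led to Papanikolas's proof of the period conjecture [Pa], and to the algebraic independence of Drinfeld logarithms [CP]. At finite places the following was known.

* Chen [Che] proved a $v$-adic ABP criterion for entire solutions. He deduced that $v$-adic multiple zeta values are graded by weight when $\deg v=1$. Tsui [Ts], and independently Adam and Estienne (see [Ts]), extended the grading to all $v$.
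* Chang–Wei–Yu [CWY] computed the transcendence degree of the crystalline periods of Carlitz motives with complex multiplication; see also Wei [We]. Matsuzuki [Ma] defined André's $v$-adic periods, following Ancona–Frățilă [AF]. He computed transcendence degrees for families of Carlitz multiple polylogarithms when $\deg v=1$.
* Chang–Chen–Mishiba [CCM1] showed that $\zeta(\mathfrak s)\mapsto\zeta(\mathfrak s)_v$ defines an algebra homomorphism. They conjectured that $\zeta(q-1)$ generates its kernel.
* Caruso–Gazda [CG, Conjecture 3] conjectured that, for a $t$-motive over $k$, the order of $L_v/P_v$ at $T=1$ is independent of $v$. Lucas [Lu, Conjecture B] stated the version for Anderson $t$-modules, which was known for Drinfeld modules over $\mathbb F_q[\theta]$. A lower bound for the order is proved in [CGL].

### New results

A *$\tau$-module* is a space $M=\mathcal K^r$ with an operator $\tau_Mx=\Phi x^{(1)}$, where $\Phi\in\mathrm{GL}_r(\mathcal K)$. Every $t$-motive over $\bar k$ gives one. Its *degree* is $\deg_t\det\Phi$, and its *slope* is its degree divided by $r$.

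In §2 we attach to $M$ a $\bar k$-space $M_{\rm dR}$ and a motivic Galois group $G_M\subset \mathrm{GL}(M_{\rm dR})$. Neither depends on a place. For each place $w$ we define special functions $\psi$ of $M$ and their periods $\operatorname{per}\psi\in M_{\rm dR}\otimes\mathbb C_w$.

**Theorem A.** *Let $\psi$ be a special function of a $\tau$-module $M$ at any place. The $\bar k$-Zariski closure of $\operatorname{per}\psi$ is the closure of one $G_M$-orbit. In particular,*
$$\operatorname{trdeg}_{\bar k}\bar k(\operatorname{per}\psi)=\dim G_M-\dim\operatorname{Stab}(\operatorname{per}\psi).$$

**Theorem B ($v$-adic period conjecture).** *Let $M$ have good reduction $\bar M$ at $v$.*

1. *The crystalline–de Rham period matrix has transcendence degree $\dim G_{M\oplus\bar M}-\dim G_{\bar M}$. If $M$ is uniformizable, this equals $\dim G_M$.*
2. *André's $v$-adic periods of $M$ generate a field of transcendence degree $\dim G_M-\dim G_{\bar M}$.*

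Part 2 is the function field analogue of the conjecture of [AF].

**Theorem C.** *Let $\phi$ be a Drinfeld $\mathbb F_q[t]$-module over $\bar k$. Let $\lambda_1,\dots,\lambda_n\in\mathbb C_v$ be points at which $\exp_\phi$ converges and takes algebraic values. If they are linearly independent over $\operatorname{End}\phi$, they are algebraically independent over $\bar k$.*

Let $\overline{\mathcal Z}$ be the $\bar k$-algebra spanned by $1$ and Thakur's multiple zeta values. Let $\overline{\mathcal Z}_v$ be its $v$-adic counterpart, as in [CCM1].

**Theorem D (Chang–Chen–Mishiba conjecture).** *For every $v$, the map $\zeta(\mathfrak s)\mapsto\zeta(\mathfrak s)_v$ induces an isomorphism $\overline{\mathcal Z}/\zeta(q-1)\overline{\mathcal Z}\cong\overline{\mathcal Z}_v$. The subspaces of weight $n$ satisfy*
$$\sum_{n\ge0}\dim\overline{\mathcal Z}_{v,n}\,x^n=\frac{(1-x^{q-1})(1-x^q)}{1-x-\dots-x^q}.$$

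Let $O$ be the integral closure of $\mathbb F_q[\theta]$ in a finite extension of $k$. Let $E$ be an Anderson $t$-module of dimension $d$ over $O$, with $E_t=\sum A_i\tau^i$. Its local factor is
$$P_v(E,T)=\det\Big(t-\sum T^iA_i\tau^i\Big)\Big/\det(t-A_0),$$
where the operators act $\mathbb F_q$-linearly on $(O/v)^d$. The local factors of a $t$-motive are recalled in §7. In both cases put $L_v=\prod_{v'\ne v}P_{v'}^{-1}\in F[[T]]$, regarded $v$-adically through $F\cong k$.

**Theorem E.**

1. *For every $E$, abelian or not, $\operatorname{ord}_{T=1}L_v(E,T)$ is independent of $v$.*
2. *Let $M$ be a $t$-motive over $k$ whose simple subquotients $M_i$ have nonzero degree. Then $\operatorname{ord}_{T=1}L_v(M,T)/P_v(M,T)$ is the same for all $v$ such that $P_v(M_i,1)\ne0$ for every $i$.*
3. *For $q\ge3$ there is a $t$-motive of rank two, with good reduction everywhere, for which this order depends on $v$.*

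We do not compute the common order, and part 2 does not treat subquotients of degree zero.

## 2. Special functions and their periods

Fix an absolute value on $\bar k$ above a place $w$ of $k$, finite or infinite, with completion $\mathbb C_w$. Let $\mathcal L=\mathcal L_w$ be the completion of $\mathbb C_w(t)$ for the Gauss norm $\|\cdot\|$. Norms of matrices are maximum norms.

Twisting extends to $\mathcal L$, and $\|f^{(1)}\|=\|f\|^q$. The residue field $\bar{\mathbb F}_q(t)$ is also a subfield of $\mathcal L$. A nonzero element fixed by twisting has norm $1$. Subtracting its residue shows that the fixed field is $F$.

A *special function of $M$ at $w$* is a vector $\psi\in\mathcal L^r$ with $\psi=\Phi\psi^{(1)}$. We call $M$ *uniformizable* if $M\otimes\mathcal L_\infty$ has a basis of special functions. Uniformizable $t$-motives have this property, since $\mathcal L_\infty$ contains the Tate algebra.

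Put $\theta_j=\theta^{q^{-j}}$. Let $M_{\rm dR}$ be the set of germs, as $j\to\infty$, of sequences $y_j\in\bar k^r$ with
$$y_j=\Phi(\theta_j)\,y_{j+1}^q.\tag{1}$$
Powers of vectors are taken entrywise. A scalar $c\in\bar k$ acts by $(y_j)\mapsto(c^{q^{-j}}y_j)$.

If $\Phi$ is regular and invertible at all $\theta_j$ with $j\ge m$, then $y\mapsto y_m^{q^m}$ identifies $M_{\rm dR}$ with $\bar k^r$. For a $t$-motive we can take $m=1$, and we get the usual de Rham realization.

The functor $M\mapsto M_{\rm dR}$ is faithful and exact, and respects tensor products. It is $F$-linear through $t\mapsto\theta$. Let $G_M$ be its group of tensor automorphisms on the Tannakian category $\langle M\rangle$ generated by $M$.

To define periods, note that
$$|\theta_j|\to1,\qquad |\theta_i-\theta_j|\to1\quad(i\ne j;\ i,j\to\infty).\tag{2}$$
This is clear at $\infty$. At $v$ it follows from $|v|\le|\theta^{q^n}-\theta|\le1$ for $n\geq1$. Hence $|\theta_j-a|\to\max(1,|a|)$ for $a\in\mathbb C_w$, and so $|g(\theta_j)|\to\|g\|$ for $g\in\mathbb C_w(t)$. Evaluation therefore extends to an isometric embedding of $\mathcal L$ in the ring of bounded sequences modulo null sequences.

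**Lemma 2.1.** *The class of a special function $\psi$ contains a unique germ $(y_j)$ in $\mathbb C_w^r$ satisfying (1).*

*Proof.* Put $(\Theta x)_j=\Phi(\theta_j)x_{j+1}^q$. The matrices $\Phi(\theta_j)$ are bounded for large $j$, so the additive map $\Theta$ contracts sufficiently small sequences. This gives uniqueness. If $x$ represents $\psi$, then $e=\Theta x-x$ is a null sequence, and $y=x+\sum_{n\ge0}\Theta^ne$ works. ∎

This germ is $\operatorname{per}\psi\in M_{\rm dR}\otimes\mathbb C_w$. By uniqueness, $\operatorname{per}$ is $F$-linear and commutes with morphisms and tensor products.

In our examples $\psi$ is a limit of rational functions that converges uniformly on the $\theta_j$, and the limiting values satisfy (1). Then $y_j$ is simply the value of $\psi$ at $\theta_j$.

We write $\mathbf 1$ for the trivial $\tau$-module of rank one. Submodules are always $\tau$-stable.

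**Lemma 2.2.**

1. *Let $K'$ be a field with an automorphism $\tau$ whose fixed field is $F$, and let $V$ be an $F$-space. Every $\tau$-stable subspace of $K'\otimes_FV$ is spanned by vectors of $V$.*
2. *If $M$ is defined over $k(t)$, so is every $\operatorname{Aut}(\bar k/k)$-stable submodule $N$.*
3. *Let $0\to W\to\mathcal E\to\mathbf 1\to0$ be exact, and suppose $\mathbf 1$ is not a subquotient of $W$. There is a smallest submodule $\mathcal E_{\min}$ mapping onto $\mathbf 1$. It is defined over $k(t)$ if the sequence is.*

*Proof.* (1) Reduce to finite dimension. The reduced echelon basis is unique, hence fixed by $\tau$.

(2) By Galois descent, $N$ is defined over some $k^{1/q^n}(t)$. Then $N=\tau_M^nN$ is defined over $k(t)$.

(3) A submodule $N$ maps onto $\mathbf 1$ exactly when $\mathcal E/N$ has no subquotient $\mathbf 1$. This condition is stable under intersection. The last assertion follows from (2). ∎

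## 3. Linear relations

The *hull* of $\psi$ is the smallest $\mathcal K$-subspace $N\subset M$ with $\psi\in N\otimes\mathcal L$. It is a submodule. The hull of a point of $M_{\rm dR}\otimes\mathbb C_w$ is defined in the same way, using $\bar k$-subspaces.

**Theorem 3.1.** *If $N$ is the hull of $\psi$, then $N_{\rm dR}$ is the hull of $\operatorname{per}\psi$.*

This is a form of the criteria of [ABP] and [Che] with no entireness hypothesis and no condition on $\Phi$. The auxiliary polynomial is that of [ABP]. Lagrange interpolation replaces their Schwarz–Jensen estimate.

*Proof.* Replace $M$ by $N$, so that the coordinates of $\psi$ are linearly independent over $\mathcal K$. Write $\operatorname{per}\psi=(y_j)$. Suppose that $\lambda_{j_0}y_{j_0}=0$ for a large $j_0$ and a nonzero row $\lambda_{j_0}$ over $\bar k$. We derive a contradiction.

*Heights.* Let $K/k$ be a finite extension over which $\Phi$ and $\lambda_{j_0}$ are defined, and let $K'$ be its perfect closure. The normalized absolute values $|\cdot|_u$ of $K$ extend uniquely to $K'$ and satisfy the product formula. We may assume that $|\cdot|$ is one of them.

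For a matrix $x$ over $K'[t]$, put $\operatorname{ht}x=\sum_u\log^+\|x\|_u$. Height is subadditive for sums and products, twisting multiplies it by $q$, and
$$\big|\log\|x\|\big|\le\operatorname{ht}x\qquad(x\ne0).\tag{3}$$

We use Siegel's lemma in this form: $e$ homogeneous linear equations over $K'$ in $n>e$ unknowns, each of height at most $H$, have a nonzero solution of height at most $eH/(n-e)+1$. Over $K$, counting dimensions with Riemann–Roch gives this bound with $1$ replaced by a constant $c(K,n,e)$. Apply that to the $q^s$-th power of the system, for large $s$, and take $q^s$-th roots.

*Step 1: propagating the relation.* Write $\Phi=B/b$ with $B$ and $b$ polynomial, and put $\lambda_{j+1}=(\lambda_jB(\theta_j))^{1/q}$. Then $\lambda_j\ne0$ and $\lambda_jy_j=0$ for all $j\ge j_0$. Since $\operatorname{ht}\lambda_{j+1}\le(\operatorname{ht}\lambda_j+O(1))/q$, there is a constant $C$ with $\operatorname{ht}\lambda_j\le C$ for all $j$. Put $H_0=2(r-1)(C+1)+1$.

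*Step 2: a lower bound.* We claim there is $c>0$ such that $\|h\psi\|\ge c$ for every nonzero row $h$ over $K'[t]$ with $\operatorname{ht}h\le H_0$, whatever its degree.

Put $f=h\psi$, which is nonzero. Write $\Phi^{-1}=B'/b'$ with $B'$ and $b'$ polynomial, and define
$$h_0=h,\quad h_{i+1}=h_i^{(1)}B',\qquad b_0=1,\quad b_{i+1}=b_i^{(1)}b'.$$
Then $b_if^{(i)}=h_i\psi$. The rows $h_0,\dots,h_r$ satisfy a nontrivial linear relation whose nonzero coefficients are minors, up to sign. Hence $\sum_{i=0}^ra_if^{(i)}=0$, with polynomials $a_i$ of bounded height that are not all zero.

Two nonzero terms of this sum have the same norm, say $\|a_i\|\|f\|^{q^i}=\|a_l\|\|f\|^{q^l}$. By (3), $|\log\|f\||$ is bounded. This proves the claim.

*Step 3: an upper bound.* Let $\varepsilon>0$. Choose a polynomial vector $G$ and a polynomial $d$ over $\mathbb C_w$ with $\|d\|=1$ and $\|\psi-G/d\|<\varepsilon$. Choose $m$ greater than $\deg G$ and $\deg d$, and put $n=2rm$.

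Next choose $J$ large, and let $j$ range over $J\le j<J+n$. By (2) and Lagrange interpolation, we can arrange that:

* $|y_j-(G/d)(\theta_j)|<\varepsilon$ and $n\operatorname{ht}\theta_j\le1$;
* $\tfrac12\|P\|\le\max_j|P(\theta_j)|\le2\|P\|$ for all polynomials $P$ of degree less than $n$.

Consider rows $h$ of degree less than $n-m$ with $h(\theta_j)\in K'\lambda_j$ for these $j$. This imposes $2r(r-1)m$ equations of height at most $C+1$ on $r(2r-1)m$ unknowns. Siegel's lemma gives a nonzero such $h$ with $\operatorname{ht}h\le H_0$.

Both $hG$ and $dh$ have degree less than $n$. Since $h(\theta_j)y_j=0$,
$$(hG)(\theta_j)=(dh)(\theta_j)\big((G/d)(\theta_j)-y_j\big).$$
Thus $\|hG\|\le4\|h\|\varepsilon$, and so $\|h\psi\|\le4e^{H_0}\varepsilon$. For small $\varepsilon$ this contradicts Step 2. ∎

## 4. Proofs of Theorems A and B

Write $\bar F$ for $\bar k$ regarded as an $F$-algebra by $t\mapsto\theta$, with trivial action of $\tau$. We use two standard facts about Tannakian categories [DM, De].

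* **(T1)** $G_M$ is the stabilizer of all the $N_{\rm dR}$, where $N$ runs over submodules of finite sums of modules $M^{\otimes a}\otimes (M^\vee)^{\otimes b}$.
* **(T2)** Representations of $G_M$ are tensor equivalent to ind-objects of $\langle M\rangle$ with an $\bar F$-module structure. Here $X_{\rm dR}$ corresponds to $X\otimes_F\bar F$.

**Lemma 4.1.** *The group $G=G_M$ is smooth.*

*Proof.* Under (T2), the regular representation $\mathcal O(G)$ corresponds to an algebra $P$ over $\mathcal K'=\mathcal K\otimes_F\bar F$. The nilradical of $P$ is $\tau$-stable. It corresponds to a proper translation-stable ideal of $\mathcal O(G)$, so it is zero.

The ring $\mathcal K'$ is zero-dimensional and is a localization of the perfect ring $\bar k\otimes_{\mathbb F_q}\bar F$. Its local rings are therefore perfect fields. So $P\otimes_{\mathcal K'}P\cong P\otimes_{\bar F}\mathcal O(G)$ is reduced, and hence so is $\mathcal O(G)$. ∎

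*Proof of Theorem A.* Let $Z$ be the Zariski closure. The ring $R=\mathcal K[\psi]\subset\mathcal L$ is a quotient of $\operatorname{Sym}M^\vee$, hence an ind-object of $\langle M\rangle$. Apply Theorem 3.1 to the special functions $(1,\psi,\dots,\psi^{\otimes n})$. It shows that $\mathcal O(Z)=R_{\rm dR}$. In particular, the irreducible variety $Z$ is $G_M$-stable.

Let $f$ be an invariant rational function on $Z$. Its ideal of denominators is nonzero and stable, and multiplication by $f$ maps it equivariantly to $\mathcal O(Z)$. By (T2) we get a nonzero $\tau$-stable ideal $I\subset R\otimes_F\bar F$ and an equivariant linear map $f':I\to R\otimes_F\bar F$.

The fixed field of $Q=\operatorname{Frac}R$ is $F$. By Lemma 2.2(1), $QI=Q\otimes_F\bar F$. So $f'$ is multiplication by a $\tau$-fixed element of $Q\otimes_F\bar F$, that is, by an element of $\bar F$. Hence $f$ is constant.

By Rosenlicht's theorem, $Z$ has a dense open orbit. This orbit contains the generic point $\operatorname{per}\psi$. ∎

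We now define the terms in Theorem B. The module $M$ has *good reduction at $v$* if $\|\Phi\|=\|\Phi^{-1}\|=1$ in some basis. The residue matrix $\bar\Phi\in\mathrm{GL}_r(\bar{\mathbb F}_q(t))$ then defines a $\tau$-module $\bar M$. We call modules with such a matrix *constant*.

Put $\Phi_{[n]}=\Phi\Phi^{(1)}\cdots\Phi^{(n-1)}$. By contraction,
$$\Psi=\lim_n\Phi_{[n]}\bar\Phi_{[n]}^{-1}$$
is the unique solution of $\Phi\Psi^{(1)}=\Psi\bar\Phi$ with $\|\Psi-1\|<1$. It is a special function of $\operatorname{Hom}(\bar M,M)$. For $t$-motives, this limit defines the crystalline–de Rham comparison [HK, CWY].

The *crystalline–de Rham period matrix* is $\operatorname{per}\Psi$. An *algebraic class* is a $\tau$-fixed vector $c$ in some $\bar M^{\otimes a}\otimes(\bar M^\vee)^{\otimes b}$. *André's periods* are the coordinates of all the $\operatorname{per}(\Psi c)$.

**Lemma 4.2.** *Let $X_0$ be constant, and let $\Psi:X_0\otimes\mathcal L_w\to X\otimes\mathcal L_w$ be a $\tau$-equivariant isomorphism. Put $\Pi=\operatorname{per}\Psi$. Then $\Pi G_{X_0}\Pi^{-1}\subset G_X$ over $\mathbb C_w$.*

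*Proof.* Let $V\subset\mathcal L^n$ be stable under an operator with constant invertible matrix. Its reduction $\bar V$ is also stable. The distance $\delta<1$ between $V$ and $\bar V\otimes\mathcal L$ in the Grassmannian satisfies $\delta=\delta^q$. Hence $V=\bar V\otimes\mathcal L$.

Apply this to $\Psi^{-1}(N\otimes\mathcal L)$, for each $N$ as in (T1). It has the form $N_0\otimes\mathcal L$ for a submodule $N_0$. So $\Pi$ maps $(N_0)_{\rm dR}\otimes\mathbb C_w$ onto $N_{\rm dR}\otimes\mathbb C_w$, and (T1) gives the result. ∎

*Proof of Theorem B.* (1) Put $\Pi=\operatorname{per}\Psi$. Its stabilizer in $G_{M\oplus\bar M}\subset G_M\times G_{\bar M}$ consists of pairs $(\Pi g\Pi^{-1},g)$. Lemma 4.2, applied to $\Psi\oplus1$, shows that every $g\in G_{\bar M}$ occurs. Theorem A gives the first formula.

If $M$ is uniformizable, apply Lemma 4.2 at $\infty$ with $X_0=\mathbf 1^r\oplus\bar M$ and $X=M\oplus\bar M$. It gives $1\times G_{\bar M}\subset G_{M\oplus\bar M}$. Hence $G_{M\oplus\bar M}=G_M\times G_{\bar M}$.

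(2) Recall that a diagonalizable subgroup of a general linear group is the pointwise stabilizer of its invariant tensors. Choose $d$ such that $\bar\Phi$ is defined over $\mathbb F_{q^d}(t)$. Then $\varphi=\bar\Phi_{[d]}$ is an automorphism of $\bar M$. After multiplying $d$ by a power of the characteristic, $\varphi_{\rm dR}$ is semisimple. It generates a diagonalizable algebraic group $\Gamma$.

In each tensor construction, $\ker(\varphi-1)$ is spanned by algebraic classes, by Galois descent for $\mathbb F_{q^d}(t)/F$. So $G_{\bar M}\subset\Gamma$, and $G_{\bar M}$ is diagonalizable. By (T2), it is therefore the pointwise stabilizer of any sufficiently large finite set of algebraic classes $c_i$.

By Lemma 4.2, the stabilizer in $G_M$ of the tuple $(\operatorname{per}\Psi c_i)$ is $\Pi G_{\bar M}\Pi^{-1}$. Apply Theorem A. ∎

## 5. Extensions and logarithms

For a $\tau$-module $W$ and $y\in W$, let $\mathcal E(W,y)=W\oplus\mathcal K$, with
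$$\tau(x,c)=(\tau_Wx+c^{(1)}y,\ c^{(1)}).$$
This is an extension of $\mathbf 1$ by $W$. The vector $(\xi,1)$ is a special function exactly when $\xi=y+\tau_W\xi$.

**Proposition 5.1.** *Suppose all simple subquotients of $W$ have the same slope $\mu\ne0$. Put $\mathcal E=\mathcal E(W,y)$, and let $S\subset(\mathcal E_{\min})_{\rm dR}$ be the affine space of vectors mapping to $1$. If $\psi=(\xi,1)$ is a special function of $\mathcal E_{\min}$ at any place, then $\operatorname{per}\psi$ is a generic point of $S$.*

The use of homotheties below follows Hardouin [Ha].

*Proof.* Replace $\mathcal E$ by $\mathcal E_{\min}$ and $W$ by $W\cap\mathcal E_{\min}$. By Theorem A, it suffices to show that $G=G_{\mathcal E}$ is transitive on $S$.

We first show that $G$ contains homotheties. By (T2), a finite-dimensional representation $V$ comes from a $\tau$-module $X$ with an action of a finite extension $F'/F$. The ring $\mathcal K\otimes_FF'$ is a product of fields permuted transitively by $\tau$, so $X$ is free over it, of rank $\dim V$.

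Put $\deg V=\deg X/[F':F]$. This does not change when $F'$ is enlarged. Determinants over $\mathcal K$ are norms of determinants over $\mathcal K\otimes_FF'$. Hence $\deg V=\deg\det V$, and $\deg$ is additive on characters.

The composition factors $V_i$ of $W_{\rm dR}$ come from subquotients of $W\otimes_FF'$, so $\deg V_i=\mu\dim V_i$. Let $H$ be the image of $G$ in $\prod\mathrm{GL}(V_i)$. It is smooth and has a faithful semisimple representation, so $H^\circ$ is reductive. The linear form $\deg$ on characters of $H$ is therefore given by a rational cocharacter of the centre of $H$. By Schur's lemma, this cocharacter acts on every $V_i$ with weight $\mu$.

A multiple of it lifts to a cocharacter of $G$, which has a single nonzero weight on $W_{\rm dR}$. So $G$ contains all homotheties of $S$ with some centre $o$.

Let $U\subset W_{\rm dR}$ be the group of translations lying in $G(\bar k)$. It is stable under $G$, and in particular under scalars, so it is a subrepresentation. The commutator of $g\in G(\bar k)$ with a nontrivial homothety is a translation by a nonzero multiple of $go-o$. Thus $go-o\in U$, and $\bar ko+U$ is a subrepresentation of $\mathcal E_{\rm dR}$ with quotient $W_{\rm dR}/U$.

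Suppose this quotient is nonzero. Then (T2) gives a nonzero morphism from $\mathcal E$ to a quotient of $W\otimes_F\bar F$. Its image has no subquotient $\mathbf 1$, so its kernel maps onto $\mathbf 1$. This contradicts minimality. Hence $U=W_{\rm dR}$. ∎

*Proof of Theorem C.* Multiplying the $\lambda_i$ by a power of $v$, we may assume that the $u_i=\exp_\phi\lambda_i$ are as small as we wish. They are linearly independent over $\operatorname{End}\phi$ in $\phi(\bar k)$, because $\exp_\phi$ is injective near $0$.

Let $H=\bar k[\tau]$ be the dual $t$-motive. Here $t$ acts by left multiplication by $\phi_t=\sum a_l\tau^l$, scalars act on the right, and $\sigma$ is right multiplication by $\tau$. We use these standard facts (see [CP]):

* $H$ is free of finite rank over $\bar k[t]$, and the matrix of $\sigma$ has determinant $c(t-\theta)$;
* $H/(\sigma-1)H\cong\phi(\bar k)$;
* $M=H\otimes\mathcal K$, with $\tau_M=\sigma^{-1}$, is simple, and $\operatorname{End}M=\operatorname{End}\phi\otimes F$.

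Thus $M$ has degree $-1$, and $M_{\rm dR}=H/(t-\theta)H$. The constant term $H\to H/\sigma H=\bar k$ gives a nonzero linear form $\delta$ on $M_{\rm dR}$.

For small $u\in\bar k\subset H$, the series $\xi_u=\sum_{j\ge0}\sigma^{-j}u$ converges uniformly on the $\theta_i$. Put $\Lambda(u)=\delta(\xi_u(\theta))$. This is an $\mathbb F_q$-linear series $u+\cdots$. In $H$ we have $t\cdot u=\sum\sigma^l(a_lu^{q^l})$, which gives $\theta\Lambda(u)=\Lambda(\phi_t(u))$. Hence $\Lambda=\log_\phi$.

Let $\mathcal E=\mathcal E(M^n,(u_i))$. By Proposition 5.1, it remains to show that $\mathcal E_{\min}=\mathcal E$. If not, some morphism $\mathcal E\to M$ is nonzero on $M^n$. After clearing denominators, this gives $\sum e_iu_i=(\sigma-1)x$, with $x\in M$ and with $e_i\in\operatorname{End}\phi$ not all zero.

If $x$ has a pole at $a$, this equation shows that it has a pole at $a^q$. So its poles lie in $\bar{\mathbb F}_q$, and $fx\in H$ for some nonzero $f\in\mathbb F_q[t]$. Then $\sum (fe_i)(u_i)=0$ in $\phi(\bar k)$, a contradiction. ∎

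## 6. Multiple zeta values

A *word* is a tuple $\mathfrak a=((s_1,u_1),\dots,(s_r,u_r))$ with $s_i\ge1$ and $u_i\in\bar k$. Its weight is $|\mathfrak a|=\sum s_i$, and $\mathfrak a^-$ is obtained by deleting its last letter. Put $\mathbb L_i=\prod_{l=1}^i(t-\theta^{q^l})$ and $\ell_\emptyset=1$, and define
$$\ell_{\mathfrak a}=\sum_{i_1\ge\dots\ge i_r\ge0}\ \prod_{l=1}^r\frac{u_l^{q^{i_l}}}{\mathbb L_{i_l}^{s_l}}.$$
Its value at $t=\theta$ is the Carlitz multiple star polylogarithm $\mathrm{Li}^\star_{\mathfrak a}$.

Let $\mathbb D$ consist of the empty word and the words with $|u_i|_\infty\le|\theta|_\infty^{s_iq/(q-1)}$ and $|u_i|_v\le1$, both inequalities being strict for $i=1$. For $\mathfrak a\in\mathbb D$, the series converges uniformly on the $\theta_j$, $j\ge0$, at both places. Indeed, $|\mathbb L_i(\theta_j)|_\infty=|\theta|_\infty^{q+\dots+q^i}$ and $|\mathbb L_i(\theta_j)|_v\ge|v|_v^i$. If all $u_i=1$, the series converges uniformly at $\infty$.

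We use the following published results.

* **(Z1)** [CCM1, §§1.2–1.3] The $\bar k$-span of the $\infty$-adic values $\mathrm{Li}^\star_{\mathfrak a}$, $\mathfrak a\in\mathbb D$, contains $\overline{\mathcal Z}$. Replacing each of these sums by its $v$-adic sum defines a $\bar k$-linear map $\phi_v$ on this span. On $\overline{\mathcal Z}$, it is the algebra homomorphism $\zeta(\mathfrak s)\mapsto\zeta(\mathfrak s)_v$, and it kills $\zeta(q-1)$.
* **(Z2)** [CCM2, IKLNP] The $k$-algebra $\mathcal Z\subset k_\infty$ of multiple zeta values is spanned by the $\mathrm{Li}^\star_{\mathfrak a}$ with all $u_i=1$. The references use non-star values, which have the same span.
* **(Z3)** [Ch, CCM2, IKLNP] The algebra $\overline{\mathcal Z}=\bar k\otimes_k\mathcal Z$ is graded by weight, with Hilbert series $(1-x^q)/(1-x-\dots-x^q)$.

Separating the terms with $i_r=0$ gives
$$\ell_{\mathfrak a}-u_r\ell_{\mathfrak a^-}=(t-\theta^q)^{-|\mathfrak a|}\ell_{\mathfrak a}^{(1)}.\tag{4}$$
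Let $I$ be a finite set of words closed under $\mathfrak a\mapsto\mathfrak a^-$. Then (4), together with $\ell_\emptyset=\ell_\emptyset^{(1)}$, defines a $\tau$-module $M_I$ with $(M_I)_{\rm dR}=\bar k^I$. The $\emptyset$-coordinate is a morphism $M_I\to\mathbf 1$. The simple subquotients of its kernel have negative degree.

*Proof of Theorem D.* Let $I$ be the set of words of weight at most $n$ with all $u_i=1$. Put $p=(\mathrm{Li}^\star_{\mathfrak a})_{\mathfrak a\in I}$ and $N=(M_I)_{\min}$. By (Z2), any element of $\overline{\mathcal Z}$ equals $c(p)$ for some $n$ and some linear form $c$ on $\bar k^I$.

*Step 1: if $\phi_v(c(p))=0$, then $c$ vanishes on $N_{\rm dR}$.* By (Z1), there is a finite set $I'\subset\mathbb D$, closed under deletion of the last letter, such that $p=\Lambda p'$. Here $p'=(\mathrm{Li}^\star_{\mathfrak a})_{\mathfrak a\in I'}$ and $\Lambda$ is a matrix over $\bar k$.

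Apply Theorem 3.1 at $\infty$ to $M_I\oplus M_{I'}$. The hull of $(p,p')$ is the graph of $\Lambda$ over the hull of $p'$, and it comes from a submodule. So there are a submodule $X\subset M_{I'}$ and a morphism $f:X\to M_I$ such that $X_{\rm dR}$ is the hull of $p'$ and $f_{\rm dR}$ is the restriction of $\Lambda$.

Now apply Theorem 3.1 at $v$. The hull of $\phi_v(p')$ is $Y_{\rm dR}$ for a submodule $Y\subset M_{I'}$. Since $\phi_v$ is linear, $Y_{\rm dR}\subset X_{\rm dR}$, and so $Y\subset X$. The hull of $\phi_v(p)=\Lambda\phi_v(p')$ is therefore $f(Y)_{\rm dR}$.

The $\emptyset$-coordinate of $\phi_v(p)$ is $1$. So $f(Y)$ maps onto $\mathbf 1$, and hence contains $N$. Since $c$ vanishes on $f(Y)_{\rm dR}$, it vanishes on $N_{\rm dR}$.

*Step 2: if $c$ vanishes on $N_{\rm dR}$, then $c(p)\in\zeta(q-1)\overline{\mathcal Z}$.* By Lemma 2.2(3), $N$ is defined over $k(t)$. So its fibre $N_{\rm dR}$ at $t=\theta$ is defined over $k$, and we may assume that $c$ has coefficients in $k$.

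Let
$$\Omega=(-\theta)^{-q/(q-1)}\prod_{i\ge1}(1-t/\theta^{q^i}),\qquad\tilde\pi=1/\Omega(\theta).$$
Then $\Omega=(t-\theta^q)\Omega^{(1)}$. For $\mathfrak b\in I$, let $\psi_{\mathfrak b}$ have coordinate $\Omega^{-|\mathfrak b|}\ell_{\mathfrak c}$ at each concatenation $\mathfrak b\mathfrak c\in I$, and coordinate $0$ elsewhere. By (4), these vectors are special functions at $\infty$. They form a triangular basis of $M_I\otimes\mathcal L_\infty$.

By Lemma 2.2(1), $N\otimes\mathcal L_\infty$ is spanned by $F$-linear combinations of the $\psi_{\mathfrak b}$. Since $N$ maps onto $\mathbf 1$, it contains one of the form $\psi_\emptyset+\sum_{\mathfrak b\ne\emptyset}a_{\mathfrak b}\psi_{\mathfrak b}$. Taking periods and applying $c$ gives
$$c(p)\in\sum_{i\ge1}\tilde\pi^i\mathcal Z.$$

Now $c(p)\in k_\infty$ and $\mathcal Z\subset k_\infty$. The elements $1,\tilde\pi,\dots,\tilde\pi^{q-2}$ are linearly independent over $k_\infty$, and $\tilde\pi^{q-1}\in k^\times\zeta(q-1)$ by Carlitz. Only the exponents $i$ divisible by $q-1$ therefore contribute, and $c(p)\in\zeta(q-1)\mathcal Z$.

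The two steps show that the kernel of $\phi_v$ on $\overline{\mathcal Z}$ lies in $\zeta(q-1)\overline{\mathcal Z}$. The other inclusion is in (Z1). The Hilbert series follows from (Z3), because $\overline{\mathcal Z}$ is a domain. ∎

## 7. Orders of vanishing

Let $\Phi$ be any $r\times r$ matrix over $F[\theta,(t-\theta)^{-1}]$, and put $\tau_\Phi y=\Phi y^{(1)}$. Define
$$P_v(T)=\det{}_F\big(1-T\tau_\Phi\mid(F[\theta]/v)^r\big),\qquad L(\Phi,T)=\prod_vP_v(T)^{-1}.$$
Thus $L(\Phi,T)=L_v/P_v$ for every $v$. The local factors of a $t$-motive are obtained by taking for $\Phi$ the matrix of its maximal model [CG].

We first express $L$ through finitely many logarithmic series, in the spirit of Lafforgue [La]. In this step we write $z$ for the variable $\theta$.

Let $\mathcal C$ be the linear Cartier operator. It sends $z^n$ to $z^{(n+1)/q-1}$ if $q\mid n+1$, and to $0$ otherwise. It satisfies $\mathcal C(g(z^q)f)=g\,\mathcal Cf$, and it sends principal parts at $a$ to principal parts at $a^q$. Moreover,
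$$\operatorname{Res}_{a^q}(g\,\mathcal Cf)=\operatorname{Res}_a(g(z^q)f).\tag{5}$$

Put $\kappa f=\mathcal C(\Phi^{\rm tr}f)$. Anderson's trace formula [An; BP, Chapter 8] concerns matrices $\Phi$ over $B[z]$, with $B$ a finite commutative $\mathbb F_q$-algebra. It says that the Euler product equals $\det(1-T\kappa)$, computed on polynomial vectors of degree at most $n$, for any large $n$.

**Lemma 7.1.** *There are vectors $y_1,\dots,y_s$ over $F[z,(t-z)^{-1}]$, an integer $m\ge1$ and a nonzero $a\in F[T]$ such that $a(T)L(\Phi,T)$ is a polynomial over $F[T]$ in the coordinates of the series*
$$\Xi_i(T)=\sum_{j\ge0}T^j\,(\tau_\Phi^jy_i)\big|_{z=t^{q^m}}.$$

*Proof.* Let $h\geq1$ bound the pole order of $\Phi$ at $z=t$. Let $\mathcal H$ be the Banach space of $r$-tuples of analytic functions on $|z|\le|t|$ over $\mathbb F_q((1/t))$. For $f\in\mathcal H$, the function
$$\kappa f=(t^q-z)^{-h}\,\mathcal C\big((t-z)^{qh}\Phi^{\rm tr}f\big)$$
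is analytic on $|z|<|t|^q$. So $\kappa$ is compact on $\mathcal H$.

Its Fredholm determinant [Se] is $L(\Phi,T)$. To see this, rescale $\Phi$ and $T$ so that $\Phi$ has entries in $\mathbb F_q[z][[1/t]]$, and apply the trace formula modulo each power of $1/t$. Both determinants are computed from the same principal minors in the monomial basis.

Let $D$ be the space of vector principal parts at $z=t$ of order at most $h$. Let $\pi f\in D$ be the principal part of $\Phi^{\rm tr}f$, and put $\kappa_0=\kappa-\mathcal C\pi$. Then
$$L(\Phi,T)=\det(1-T\kappa_0)\cdot\det\big(1-T\pi(1-T\kappa_0)^{-1}\mathcal C\mid D\big).\tag{6}$$
The operator $\kappa_0$ preserves $F[z]^r$, and sends degree $n$ to degree at most $n/q+O(1)$. So the first factor in (6) lies in $F[T]$, and $(1-T\kappa_0)^{-1}$ preserves $F(T)[z]^r$.

Let $f_0$ be the image under $\mathcal C$ of a standard basis vector of $D$. Define $f_{j+1}$ by applying $\mathcal C$ to the principal part of $\Phi^{\rm tr}f_j$ at $t^{q^{j+1}}$. Then $f_j$ is a principal part at $t^{q^{j+1}}$ of order at most $h$.

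Let $e_j$ be the polynomial part of $\Phi^{\rm tr}f_j$. It has bounded degree, and $\kappa_0f_j=f_{j+1}+\mathcal Ce_j$. Hence
$$(1-T\kappa_0)^{-1}f_0=\sum T^jf_j+T(1-T\kappa_0)^{-1}\mathcal C\sum T^je_j.$$
The entries of the finite matrix in (6) are therefore affine combinations, over $F(T)$, of the coefficients of $\sum T^j\pi f_j$ and $\sum T^je_j$.

Each coefficient of $\pi f_j$ or $e_j$ is a fixed linear combination of Taylor coefficients of $f_j$ at $t$ or at $\infty$. By the residue theorem, it equals $\operatorname{Res}_{t^{q^{j+1}}}(y^{\rm tr}f_j)$, for a vector $y$ over $F[z,(t-z)^{-1}]$ that is independent of $j$. Repeated use of (5) turns this into
$$\operatorname{Res}_{t^q}\big((\tau_\Phi^jy)^{\rm tr}f_0\big).$$

Finally, choose $l$ with $q^l\ge h$. For $j\ge l$,
$$\tau_\Phi^jy\equiv\Phi_{[l]}\cdot(\tau_\Phi^{j-l}y)\big|_{z=t^{q^{l+1}}}\pmod{(z-t^q)^h}.$$
This proves the lemma with $m=l+1$. ∎

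Let $\widehat{\mathcal K}_v\subset\mathcal L_v$ be the closure of $k(t)=F(\theta)$, and let $\widehat{\mathcal O}_v$ be its valuation ring. This is the completion of $F(\theta)$ at the prime $v$ of $F[\theta]$.

Call $v$ *regular* for $\Phi$ if $\tau_\Phi$ has no nonzero fixed vector in $\widehat{\mathcal K}_v^{\,r}$. A fixed vector modulo $v$ lifts to a fixed vector by iteration. So $P_v(1)\ne0$ at regular places.

**Proposition 7.2.** *The series $L(\Phi,T)$ is $v$-adically meromorphic for every $v$. Suppose $\Phi$ defines a simple $\tau$-module $M$ over $k(t)$ of nonzero degree. Then its order at $T=1$ is the same at all regular places.*

*Proof.* Take $y=(y_1,\dots,y_s)$ and $m$ from Lemma 7.1. Write
$$P_v(T)\sum_jT^j\tau_\Phi^jy=\sum_jT^j\eta_j.$$
Put $e=r\deg v$. Then $\eta_{e+j}=\tau_\Phi^j\eta_e$, and $\|\eta_e\|<1$ by the Cayley–Hamilton theorem.

For $g\in\mathbb F_q(t,\theta)$ we have $g(\theta_i,\theta)^{q^i}=g(\theta,\theta^{q^i})$. The matrices $\Phi(\theta,\theta^{q^i})$, $i\ge1$, are $v$-adically bounded. Hence there are $C$ and $\rho<1$ such that
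$$|\eta_{e+j}(\theta_i)|\le C^j\rho^{q^j}\qquad(i\ge1,\ j\gg0).\tag{7}$$
Taking $i=m$ shows that each $P_v\Xi_l$ is entire. By Lemma 7.1, $L$ is meromorphic.

Now assume that $M$ is simple of nonzero degree, and fix $n\geq1$. Put
$$W=M^s\otimes_{\mathbb F_q}\mathbb F_q[\epsilon]/(\epsilon^n),\qquad\tau_W=(1+\epsilon)\tau_\Phi,\qquad\mathcal E=\mathcal E(W,y).$$
These modules do not depend on $v$.

By Lemma 2.2(2), $M\otimes\mathcal K$ is the sum of the Galois conjugates of one simple submodule. So all simple subquotients of $W\otimes\mathcal K$ have the same nonzero slope.

Let $v$ be regular. By (7), the series
$$\xi_v=P_v(1+\epsilon)^{-1}\sum_j(1+\epsilon)^j\eta_j$$
converges in $W\otimes\widehat{\mathcal K}_v$, and uniformly on the $\theta_i$. So $\psi_v=(\xi_v,1)$ is a special function of $\mathcal E$. In the coordinates given by $\theta_m$, its period lists the first $n$ Taylor coefficients at $T=1$ of the $v$-adic continuations of the $\Xi_l$.

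The quotient $\mathcal E/\mathcal E_{\min}$ is defined over $k(t)$, and is an iterated extension of copies of $M$. By regularity, it has no nonzero fixed vector over $\widehat{\mathcal K}_v$. So $\psi_v$ is a special function of $\mathcal E_{\min}$.

By Proposition 5.1, the points $\operatorname{per}\psi_v$, for all regular $v$, are generic points of the same affine space $S$. By Lemma 7.1, the condition $\operatorname{ord}_{T=1}(aL)\ge n$ is a system of polynomial equations over $k$ in $\operatorname{per}\psi_v$. This system does not depend on $v$. So it holds for all regular $v$ or for none. Since $n$ was arbitrary, the orders agree. ∎

*Proof of Theorem E.* Take a maximal flag of $\tau_\Phi$-stable subspaces of $k(t)^r$. Since $F[\theta]$ is a principal ideal domain, $F[\theta]^r$ has a basis adapted to this flag. In that basis $\Phi$ is block triangular, and $P_v$ and $L$ are products over the diagonal blocks.

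The column span of a block is stable. So each block is either zero, and contributes $1$, or defines a simple $\tau$-module. We check the hypotheses of Proposition 7.2 for the nonzero blocks.

(1) Choosing a basis of $O$ over $\mathbb F_q[\theta]$ reduces us to $O=\mathbb F_q[\theta]$. Let $\Phi$ be the block companion matrix with first block row $\big((t-A_0)^{-1}A_i\big)_{i\ge1}$ and identity blocks just below the diagonal. Its local factors are the $P_v(E,T)$.

Modulo $1/t$, the matrix $\Phi$ is nilpotent with entries in $\mathbb F_q$. So the degrees in $t$ of the entries of $\Phi_{[n]}$ tend to $-\infty$. This property survives a change of basis and passes to the diagonal blocks. In particular, each nonzero block $\Phi'$ has negative degree.

For large $n$, write $\Phi'_{[n]}=B/b$ over $\mathbb F_q[\theta,t]$, with $b$ monic in $t$ and $\deg_tB<\deg_tb$. A fixed vector $x$ satisfies $(b-B\tau^n)x=0$. Let $O_v$ be the valuation ring of $k_v$. For each $i\ge0$,
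$$\widehat{\mathcal K}_v/v^i\widehat{\mathcal O}_v=F\otimes_{\mathbb F_q}(k_v/v^iO_v).$$
On vectors over this quotient, $b-B\tau^n$ is a monic polynomial in $t$ whose coefficients act on the second factor. It is therefore injective: clear denominators and look at the leading coefficient. So $x\equiv0\pmod{v^i}$ for every $i$, and $x=0$.

Every place is thus regular for every block. In particular $P_v(E,1)\ne0$, and Proposition 7.2 proves (1).

(2) The blocks are the $\tau$-modules of the $M_i$. Suppose $x\ne0$ is a fixed vector of $M_i\otimes\widehat{\mathcal K}_v$. Let $N$ be the maximal model of $M_i$, and put $\Lambda=\widehat{\mathcal O}_vN+\widehat{\mathcal O}_vx$.

Then $\Lambda\cap N[1/v]$ is a model that contains $N$ and generates $\Lambda$. By maximality, $x\in\widehat{\mathcal O}_vN$. Its reduction modulo $v$ is nonzero, since otherwise $x=\tau_{M_i}^nx\to0$. Hence $P_v(M_i,1)=0$. So the places in (2) are regular for every block.

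(3) Let $M$ have matrix
$$\Phi=\begin{pmatrix}0&-1\\[2pt]\dfrac1{t-\theta}&\dfrac{t+1}{t-\theta}\end{pmatrix}.$$
Its determinant is $(t-\theta)^{-1}$, so $M$ has good reduction everywhere. Also $\det(1-\Phi)=-\theta/(t-\theta)$. Therefore $P_\theta(1)=0$ and $P_{\theta-1}(1)\ne0$.

Modulo $t$, the matrix becomes $\left(\begin{smallmatrix}0&-1\\-u&-u\end{smallmatrix}\right)$ with $u=1/\theta$. It is nilpotent at $u=0$. So $L_\theta\bmod t$ is the Euler product of this matrix over the whole affine $u$-line.

The operator $\kappa$ sends degree $n$ to degree at most $(n+2)/q-1$, which is less than $n$ when $q\ge3$. The trace formula gives $L_\theta\equiv1\pmod t$. Each $L_v$ is entire [CG], so $L_\theta(1)\ne0$.

Thus $L_v/P_v$ has a pole at $T=1$ for $v=\theta$, and has none for $v=\theta-1$. ∎
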